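\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\map}{\mathrm{map}}

\title[Gauge groups and the Feder--Gitler conjecture]{The $A_n$-types of $\SU(2)$-gauge groups and the Feder--Gitler conjecture at the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The gauge groups of principal $\SU(2)$-bundles over $S^4$ are classified up to $A_n$-equivalence for every $n$, and the Feder--Gitler conjecture on self-maps of $\HP^n$ is proved at the prime 2 for $n\ge 8$. Both results rest on a fiberwise form of James's exponent theorem for $S^3$.
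\end{abstract}

\maketitle

\section{Introduction}

The \emph{gauge group} of a principal $G$-bundle is the group of its automorphisms over the identity of the base. When $G$ is a compact connected simple Lie group, the bundles over $S^4$ are indexed by $k\in\pi_3(G)\cong\Z$, and we write $\g_k$ for their gauge groups. Kono \cite{K} showed that for $G=\SU(2)$ the homotopy type of $\g_k$ is classified by the greatest common divisor $(k,12)$, where 12 is the order of a Samelson product. Classifications of the same form have since been found for many other groups; see \cite{HKST} for the exceptional groups at odd primes.

These results forget the multiplication. To retain it, one classifies up to $A_n$-equivalence \cite{St}. This means homotopy equivalence for $n=1$, H-equivalence for $n=2$, and equivalence of classifying spaces for $n=\infty$. The groups $\g_k$ have finitely many $A_n$-types for each finite $n$ \cite{CS,T1}, and infinitely many $A_\infty$-types \cite{Tk,KT}.

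Even for $G=\SU(2)$ this classification has been incomplete. Crabb and Sutherland \cite{CS} classified the H-types by $(k,180)$. Tsutaya \cite{T2,T3}, building on Tsukuda \cite{Tk}, classified the $A_n$-types away from 2. At the prime 2, K-theory gives a lower bound of about $2^n$ for the integer that replaces 12, whereas the available upper bound was $4^n$. Our first aim is to close this gap. Put
$$\gamma_n=4^{\lceil n/2\rceil}\prod_{p\text{ odd prime}}p^{\lfloor 2n/(p-1)\rfloor},$$
so that $\gamma_1,\gamma_2,\gamma_3,\gamma_4$ are $12$, $180$, $15120$, $226800$.

\begin{theorem}\label{main1}
Let $G=\SU(2)$ and $n\ge1$. Then $\g_k$ and $\g_l$ are $A_n$-equivalent if and only if $(k,\gamma_n)=(l,\gamma_n)$.
\end{theorem}

No localization is involved in this statement. It comes down to a question on $\pi_4$ of $\map(\HP^n,\HP^\infty)$. The corresponding question on $\pi_0$ is older: which integers $k$ occur as the degree, on $H^4$, of a self-map of $\HP^n$? Equivalently, which power maps of $\SU(2)$ are $A_n$-maps? In 1973, Feder and Gitler \cite{FG} showed that such a $k$ satisfies
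\begin{equation}\label{FG}
\prod_{i=0}^{m-1}(k-i^2)\equiv0\mod\begin{cases}(2m)!&m\text{ even}\\(2m)!/2&m\text{ odd}\end{cases}\qquad(1\le m\le n),
\end{equation}
and they conjectured the converse. The conjecture is known for $n\le5$ (see \cite{M,Gr}), and McGibbon \cite{M} treated its stable analogue.

\begin{theorem}\label{main2}
Let $n\ge8$ and $k\in\Z_{(2)}$. The following are equivalent:
\begin{enumerate}
\item $k$ is the degree of a self-map of $\HP^n_{(2)}$;
\item the congruences \eqref{FG} hold in $\Z_{(2)}$;
\item $k\equiv1\bmod8$, or $k\equiv0\bmod 2^{2\lfloor\log_2n\rfloor+1}$.
\end{enumerate}
\end{theorem}

The new part is the construction of the maps of even degree, none of which extends to $\HP^\infty$ unless $k=0$. We do not settle the cases $n=6,7$, and we do not consider the conjecture at odd primes.

Let $\ad$ be the bundle over $\HP^\infty$ associated with the conjugation action of $\SU(2)$ on itself. James \cite{J} proved that 4 annihilates the 2-torsion of $\pi_*(S^3)$. Applied cell by cell, this costs a factor of 4 for each cell of the base. Both theorems depend on the fact that one factor suffices for the two cells of $\HP^1$.

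\begin{theorem}\label{exponent}
Localized at 2, the fourth power map of the fiberwise loop space $\Omega^5\ad$ is fiberwise null homotopic over $\HP^1$.
\end{theorem}

\section{Gauge groups and projective spaces}

Put $G=\SU(2)=S^3$ and $B=BG=\HP^\infty$, and let $\epsilon\colon S^4\to B$ be the bottom cell. Fiberwise maps between bundles with base sections are always pointed. By \cite{Go} we have $B\g_k\simeq\map(S^4,B;k\epsilon)$, so evaluation is a fibration $B\g_k\to B$ with fiber $\Omega^4_kB$. By \cite{St}, a map $H\to H'$ between topological groups is an $A_n$-map if and only if its adjoint $\Sigma H\to BH'$ extends over the projective space $B_nH$. Note that $B_nG=\HP^n$.

Let $f\colon X\to B$ be a map from a connected finite complex, and write $\Gamma(X;-)$ for the space of sections over $X$. The map $f$ lifts to $B\g_k$ if and only if $k\epsilon\vee f$ extends over $S^4\times X$. This in turn means that $k$ lies in the image of $\pi_3\Gamma(X;\ad)\to\pi_3(G)$. The fiberwise 3-connected cover gives an exact sequence
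$$\pi_3\Gamma(X;\ad)\to\Z\to\pi_2\Gamma(X;\ad\langle3\rangle).$$
Let $o(f)$ be the image of 1. Then $f$ lifts to $B\g_k$ if and only if $k\,o(f)=0$. We write $o_n$ for $o(f)$ when $f$ is the inclusion of $\HP^n$. Up to sign, $o_1$ is the Samelson product $\langle1_G,1_G\rangle$, which generates $\pi_6(G)\cong\Z/12$.

The next proposition is essentially contained in \cite{CS,T3}.

\begin{proposition}\label{sufficient}
If $a>0$, $a\,o_n=0$ and $(k,a)=(l,a)$, then $\g_k$ and $\g_l$ are $A_n$-equivalent.
\end{proposition}

\begin{proof}
Let $E_k\to\HP^n$ be the restriction of $B\g_k\to B$. Given a prime $p$, choose $u$ prime to $p$ with $l\equiv uk\bmod a$. A degree $u$ self-map of $S^4$ induces a fiberwise $p$-local equivalence $E_k\to E_{uk}$. The loop sum with a section of $E_{l-uk}$ is a fiberwise equivalence $E_{uk}\to E_l$. The fibers are simple spaces with finite homotopy groups, so $E_k$ is the fiber product of its fiberwise localizations. Hence $E_k\simeq E_l$ over $\HP^n$.

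The composite $B_n\g_k\to E_k\simeq E_l\to B\g_l$ defines an $A_n$-map $\g_k\to\g_l$ over $G$. It is an equivalence on the fibers $\Omega^4G$, so it is an equivalence.
\end{proof}

For the converse we use complexes $X=S^4\cup e^8\cup\dots\cup e^{4m}$. The degree of a map $X\to B$ means its degree on $S^4$.

\begin{lemma}\label{invariance}
Suppose that $\g_k$ and $\g_l$ are $A_n$-equivalent. Then $(k,12)=(l,12)$. Moreover, let $m\le n$ and localize at $p$. If some map $X\to B$ of unit degree lifts to $B\g_l$, then some such map lifts to $B\g_k$.
\end{lemma}

\begin{proof}
The connecting map $\pi_3(G)\to\pi_6(G)$ of $B\g_k\to B$ sends 1 to $\pm k\,o_1$. Hence $\pi_2(\g_k)\cong\Z/(k,12)$, and $\pi_3(\g_k)\to\pi_3(G)$ has finite kernel and image of index $12/(k,12)$. So $(k,12)=(l,12)$, and an equivalence $\g_l\to\g_k$ commutes up to sign with the maps to $\pi_3(G)$.

The space $B_{i+1}\g_l$ is obtained by coning off the homotopy fiber of $B_i\g_l\to B\g_l$. Thus a map $X\to B\g_l$ lifts cell by cell to $B_m\g_l$, starting with a suspension $S^4\to\Sigma\g_l$. Compose this lift with the map $B_m\g_l\to B\g_k$ given by the $A_n$-equivalence.
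\end{proof}

\section{The fiberwise exponent of $S^3$}

In this section we localize at 2. Cohen \cite{C1}, following Selick \cite{Se}, showed that $\Omega^2(S^3\langle3\rangle)$ is a retract of a space of maps from a Moore space to $S^5$. We construct a looped retraction of this kind whose suspension is explicit, so that it can be compared with conjugation.

We take $\nu'=\langle1_G,1_G\rangle$ and use the following from \cite{To}:
$$\pi_6(S^3)=\Z/4\{\nu'\},\qquad\pi_8(S^3)=\Z/2\{\nu'\eta_6^2\},$$
$$\pi_9(S^3)=\pi_{10}(S^3)=0,\qquad\pi_{12}(S^3)\cong(\Z/2)^2,$$
$$2\nu'=\eta_3^3,\qquad H(\nu')=\eta_5,\qquad\eta_3\circ\Sigma\nu'=0,\qquad\eta_6\nu_7=0.$$
Here $H$ is the James--Hopf invariant. For $r$ odd and $f\colon\Sigma^2A\to S^r$ we have
\begin{equation}\label{James}
2H(f)=0,\qquad[2]\circ f=2f+w_r\circ H(f),
\end{equation}
where $[2]$ is the degree 2 map and $w_r$ is the Whitehead square, which satisfies $2w_r=0$. If $H(f)=0$, then $f$ is a suspension. See \cite{J,C2} for these facts.

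Put $L=\Omega^3_0S^3$. Atomicity results such as the next lemma go back to \cite{C1,CPS}. We include a proof.

\begin{lemma}\label{atomic}
A self-map $e$ of $L$ which is bijective on $\pi_1$ and $\pi_2$ is an equivalence.
\end{lemma}

\begin{proof}
We first show that the mod 2 Hurewicz map of $L$ vanishes in degrees $\ge3$. By \cite{CLM}, $H_*(\Omega^2S^3)=\F_2[u_0,u_1,\dots]$, where $u_c$ is primitive of degree $2^{c+1}-1$ and $Sq^1_*u_c=u_{c-1}^2$. Also $H_*(L)$ is polynomial on classes $y_{a,c}$ $(a+c\ge1)$ whose homology suspensions are $u_c^{2^a}$. These generators have distinct degrees.

A nonzero spherical class is primitive and is annihilated by the dual Steenrod operations. So it equals $\xi^{2^r}$ for an indecomposable $\xi$ with the same two properties. By suspending, we see that $\xi\equiv y_{a,0}$ modulo decomposables for some $a$. The double loop map $\Omega^2S^3\to L$ extending $\eta\colon S^1\to L$ sends $u_0$ to $y_{1,0}$, and hence sends each $u_c$ to a nonzero primitive. A primitive of odd degree is determined by its indecomposable part, so $\xi$ is the image of $u_{a-1}$. Since $Sq^1_*\xi=0$, we get $a=1$. The H-map $L\to\Omega^3_0\mathrm{Sp}\simeq B\OO$ is nonzero on $y_{1,0}^{2^r}$, and for $r\ge2$ it is zero on the finite group $\pi_{2^r}(L)$. Thus $r\le1$, as claimed.

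Suppose that $d\ge3$ is the first degree in which $e_*$ is not bijective. The Postnikov section $L[d]$ has finitely many self-maps up to homotopy, so some iterate $e'$ of $e$ is idempotent on it. Then $1-e'$ is trivial on $L[d-1]$. It therefore lifts to a map $L[d]\to K(\pi_d(L),d)$ which induces the projection of $\pi_d(L)$ onto a nonzero summand. This gives a mod 2 cohomology class which is nonzero on a spherical class, a contradiction.
\end{proof}

Let $P^r(m)=S^{r-1}\cup_me^r$, with bottom cell $i$ and pinch map $\pi$. Put $P^r=P^r(2)$, $M=P^2$ and $M'=P^2(4)$. Let $\bar\eta\colon P^{r+2}\to S^r$ be the iterated suspension of an extension of $\eta_3$, so that $2\bar\eta=\eta^2\pi$.

The identity of $P^4$ has order 4, so it extends to a map $\mu\colon\Sigma M\wedge M'\to\Sigma^2M$. Let $c\colon S^5\to P^4\wedge M$ represent the generator of $H_5(P^4\wedge M;\Z)\cong\Z/2$. By the Freudenthal theorem, $c$ has an extension $\bar c\colon P^6(4)\to P^4\wedge M$ which is a suspension and satisfies
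\begin{equation}\label{cbar}
\Sigma^2\bar c=(1_{P^4}\wedge\mu)\circ(\Sigma c\wedge1_{M'}).
\end{equation}
For a space $Z$ and a map $t\colon Z\wedge P^4\to S^r$ with $r\ge5$, define
$$E(t)=\bar\eta\circ(t\wedge1_M)\circ(1_Z\wedge\bar c)\colon Z\wedge P^6(4)\to S^r.$$
This is additive in $t$.

\begin{lemma}\label{desuspend}
For $r=5$, the map $E(t)$ is a suspension.
\end{lemma}

\begin{proof}
By the definition of $H$ on the James construction, $H(t\wedge1_M)$ is the smash product of $H(t)$ with the reduced diagonal of $M$. This diagonal is $(i\wedge i)\circ\pi$. Since $\bar\eta$ and $\bar c$ are suspensions, for every $r\ge5$ we get
$$H(E(t))=\eta^2\circ(H(t)\wedge\pi)\circ(1_Z\wedge\bar c)=[2]\circ E(Ht).$$
Using this twice together with \eqref{James}, we obtain for $r=5$
$$H(E(t))=E(2Ht)+w_9\circ[2]\circ E(HHt)=0.\qedhere$$
\end{proof}

For a map $f$ into $S^3$, put $\Theta f=\nu'\circ(1_{S^3}\wedge f)$. We regard a map $Z\to L$ as a map $x\colon Z\wedge S^3\to S^3$.

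\begin{proposition}\label{section}
There is a map $s\colon L\to\map_*(P^4(4),S^3)$ whose restriction to the bottom cell is homotopic to the identity of $L$, and such that $\Theta(s(x))=s(\Theta x)$ whenever $Z$ is a double suspension.
\end{proposition}

\begin{proof}
By \eqref{James}, the Hopf invariant of the evaluation $\Sigma^2\Omega^2S^3\to S^3$ extends over $\Omega^2S^3\wedge P^3$. Thus each $x\colon\Sigma^2A\to S^3$ gives an extension $t(x)\colon A\wedge P^3\to S^5$ of $H(x)$, naturally in $A$. Since $t(\nu')=\pm\bar\eta$, we have $t(\eta_3^3)=2\bar\eta\ne0$. By naturality $t(\eta_3)\ne0$. Hence $t(\eta_3)=\pi$ and $t(\eta_3^2)=\eta_5\pi$.

Apply Lemma \ref{desuspend} to $t(x)$ for the universal map $x\colon L\wedge S^3\to S^3$. We get $\alpha\colon L\wedge P^5(4)\to S^4$ with $\Sigma\alpha=E(t(x))$. Its composite with $\epsilon\colon S^4\to B$ has an adjoint $s_0\colon L\to\map_*(P^4(4),S^3)$. Let $e\colon L\to L$ be the restriction of $s_0$ to the bottom cell. Since $(\pi\wedge1_M)\circ c=i$, the map $e$ fixes $\eta_3$ and $\eta_3^2$. So it is an equivalence by Lemma \ref{atomic}. Put $s=s_0\circ e^{-1}$.

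Now let $Z$ be a double suspension and $x\colon Z\wedge S^3\to S^3$. Put
$$t=t(e^{-1}x),\qquad y=(t\wedge1_M)\circ(1_Z\wedge c)\colon Z\wedge S^5\to P^7.$$
The homotopy fiber of $\epsilon$ is $\nu_4\colon S^7\to S^4$. Therefore, modulo maps that factor through $\nu_5$,
\begin{equation}\label{suspension}
\Sigma^2s(x)\equiv E(t),\qquad\Sigma^2x\equiv\bar\eta\circ y.
\end{equation}
We claim that for some $\delta\in\Z/2$ independent of $x$,
\begin{equation}\label{defect}
\Theta(s(x))-s(\Theta x)=\delta\,\nu'\circ\eta_6\circ\Sigma^4x\circ\pi.
\end{equation}
In proving this we permute sphere coordinates, identifying Moore spaces by equivalences of degree one on the bottom cell. Two such identifications differ at most by $i\eta\pi$, which affects only the value of $\delta$.

Since $\Theta x$ is the composite of $\nu'$ with a triple suspension, naturality gives $s(\Theta x)=s(\nu')\circ(\Sigma^2x\wedge1_{M'})$. The maps $\nu'\circ\nu_6$ and $s(\nu')\circ(\nu_5\wedge1_{M'})$ vanish because $\pi_9(S^3)=\pi_{10}(S^3)=0$. So the error terms in \eqref{suspension} do not contribute to either term on the left of \eqref{defect}.

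Let $\omega\colon S^7\to B$ and $\bar\omega\colon S^6\wedge M'\to B$ be the adjoints of $\nu'$ and $s(\nu')$. By \eqref{cbar}, the adjoints of $\Theta(s(x))$ and $s(\Theta x)$ are the composites of $\Sigma y\wedge1_{M'}$ with
$$\omega\circ\bar\eta\circ(1_{S^5}\wedge\mu)\qquad\text{and}\qquad\bar\omega\circ(\bar\eta\wedge1_{M'}),$$
respectively. These two maps $P^8\wedge M'\to B$ agree on $P^8\wedge S^1$. So they differ by an element of
$$[P^{10},B]\cong[P^9,S^3]=\Z/2\{\nu'\eta_6\bar\eta\}.$$
Now \eqref{defect} follows from \eqref{suspension} and $\eta_6\nu_7=0$.

Finally, replace $s(x)$ by $s(x)+\delta\,\eta_3\circ\Sigma x\circ\pi$. This changes $\Theta(s(x))$ by the right side of \eqref{defect}. It does not change $s(\Theta x)$, since $\eta_3\circ\Sigma\nu'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Over $\HP^1$, the bundles $\Omega^5\ad$ and $\map_*(P^6(4),\ad)$ have clutching functions $(g,x)\mapsto gxg^{-1}=[g,x]\,x$ for $g\in S^3$. The commutator here is $\Theta$. By Proposition \ref{section}, the H-map $\Omega^2s$ commutes with the clutching functions up to homotopy. So it extends to a fiberwise map $\bar s\colon\Omega^5\ad\to\map_*(P^6(4),\ad)$. The composite $i^*\circ\bar s$ is a fiberwise equivalence, and $4\circ i^*$ is fiberwise null homotopic.
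\end{proof}

\section{The order of $o_n$}

Let $v_p$ be the $p$-adic valuation. For $m\ge2$, let $X_m$ be obtained from $\HP^{m-1}$ by attaching a $4m$-cell along twice the Hopf map. Let $f_m\colon X_m\to\HP^m\subset B$ be the map which is the identity on $\HP^{m-1}$ and has degree 2 on the top cell. The odd primary statements of this section are due to Tsutaya \cite{T2,T3}, and we include their short proofs.

\begin{proposition}\label{upper}
We have $\gamma_no_n=0$. Localized at 2, we also have $2^mo(f_m)=0$ for odd $m\ge3$.
\end{proposition}

\begin{proof}
Localize at 2 and suppose that $4^ro_{2r}=0$, which holds for $r=0$. Then $4^ro_{2r+2}$ comes from the relative group $\pi_2\Gamma(\HP^{2r+2},\HP^{2r};\ad\langle3\rangle)$. The complement of $\HP^{2r}$ in $\HP^{2r+2}$ is a vector bundle of rank $8r+4$ over a line $\HP^1$. For $r\ge1$ this bundle has a trivial summand of rank 3. So the relative group consists of fiberwise maps into $\Omega^5\ad$ over $\HP^1$, and 4 annihilates it by Theorem \ref{exponent}. For $r=0$ the relative group embeds in $\pi_6(S^3)$, since $\pi_{10}(S^3)=0$. Hence $4^{r+1}o_{2r+2}=0$.

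For $m=2r+1$, the class $4^ro_m$ comes from $\pi_{4m+2}(S^3)$ on the top cell. Its pullback to $X_m$ is twice a class from this group, so it is annihilated by 2.

Now localize at an odd prime $p$, and let $q$ be an odd integer generating $(\Z/p)^\times$. Sullivan's self-map $\psi$ of $B$ of degree $q^2$ (see \cite{R}) induces a fiberwise equivalence $\psi_*\colon\ad\to\psi^*\ad$ of degree $q^2$. The operator $\psi_*^{-1}\psi^*$ multiplies $o_m$ by $q^{-2}$, and it multiplies classes from the top cell of $\HP^m$ by $q^{2m-2}$. So if $p^ro_{m-1}=0$, then $p^ro_m=0$ unless $p-1$ divides $2m$. In any case $p^{r+1}o_m=0$, since $p$ annihilates $\pi_{4m+2}(S^3)$ \cite{Se}.
\end{proof}

The lower bound uses the K-theoretic method of \cite{CS,Tk,T2}.

\begin{proposition}\label{lower}
Localize at $p$, and suppose that a map $f\colon X\to B$ of unit degree lifts to $B\g_k$.
\begin{enumerate}
\item If $p$ is odd and $X=\HP^{j(p-1)/2}$, then $v_p(k)\ge j$.
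\item If $p=2$ and $m$ is odd, then $v_2(k)\ge m+1$ for $X=\HP^m$, and $v_2(k)\ge m$ for $X=X_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x^2$ for the generator of $H^4(B)$. The reduced Hopf bundle has Chern character $y=2\cosh x-2$. Put $\sinh x/x=\sum_me_my^m$. The inverse series is
$$\frac{x}{\sinh x}=\sum_{m\ge0}(-1)^m\frac{m!^2}{(2m+1)!}y^m.$$
The integer $(2m+1)!/m!^2$ has 2-adic valuation at most $m$, with equality exactly for $m=0,1$. For odd $p$ its valuation is at most $2m/(p-1)$, with equality exactly for $m=0,(p-1)/2$. Inverting, we get $v_2(e_m)=-m$, and $v_p(e_m)=-j$ for $m=j(p-1)/2$.

An extension $S^4\times X\to B$ of $k\epsilon\vee f$ sends $x^2$ to $f^*x^2+ku$, where $u$ generates $H^4(S^4)$. The pullback of the Hopf bundle, minus its pullback along $f$, is then a class in $\widetilde{KSp}(S^4\wedge X_+)\cong KO(X)$ with Chern character $ku\,f^*(\sinh x/x)$. Hence $k\sum_ie_if^*y^i$ is the Chern character of an element of $KO(X)$.

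If $X=\HP^m$, then $f$ is an equivalence onto $\HP^m$. The Chern characters of $KO(\HP^m)$ are spanned by $y^i$ for even $i$ and $2y^i$ for odd $i$. If $X=X_m$ with $m$ odd, then $f\colon X_m\to\HP^m$ is an equivalence below the top cell, on which its degree is twice a unit. So the last generator becomes $f^*y^m$ instead of $2f^*y^m$. The assertions follow from the coefficient of the top power of $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Sufficiency follows from Propositions \ref{sufficient} and \ref{upper}. Conversely, suppose that $\g_k$ and $\g_l$ are $A_n$-equivalent and that $v_p(k)<j=v_p((l,\gamma_n))$ for some prime $p$. If $p=2$, then $j\ge3$ by Lemma \ref{invariance}. Put
$$X=\begin{cases}\HP^{j(p-1)/2}&p\text{ odd}\\\HP^{j-1}&p=2,\ j\text{ even}\\X_j&p=2,\ j\text{ odd.}\end{cases}$$
Then $\dim X\le4n$, and by Proposition \ref{upper} the standard map $X\to B$ lifts $p$-locally to $B\g_l$. Lemma \ref{invariance} and Proposition \ref{lower} give $v_p(k)\ge j$, a contradiction. The same argument applies with $k$ and $l$ interchanged.
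\end{proof}

\section{Invariant maps: the case of $\OO(2)$}

From now on $B$ is localized at 2. Sphere bundles that occur as targets are localized fiberwise, which does not affect maps into $B$.

A map $\HP^n\to B$ is a $G$-invariant map on the unit sphere $S(\HH^{n+1})$. We will first construct maps that are invariant under the normalizer of the maximal torus, because its representations admit squaring maps. Pulling back along a squaring map multiplies the degree by 4, and we show that it also allows us to double the dimension of the domain.

Let $\Gamma$ be a compact Lie group, let $\iota\colon S\to K$ be a map of finite $\Gamma$-complexes, and let $f\colon K\to B$ be invariant. Write $\underline K=S\times K$ and $\underline B=S\times B$ for the bundles over $S$ with base sections $\iota$ and $f\iota$. Put $\underline f=1\times f\colon\underline K\to\underline B$. Note that $\Omega\underline B$ is the pullback of $\ad$ along $f\iota$.

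\begin{lemma}\label{extension}
The map $f$ extends to an invariant map on the join $K*S$ if and only if $\underline f$ is equivariantly fiberwise null homotopic.
\end{lemma}

\begin{proof}
An extension is an unpointed equivariant homotopy from $\underline f$ to a map that is constant on each fiber. Follow it by the homotopy through such maps given by the reversed track of the base section. The total track of the base section is then null homotopic, so the homotopy can be made pointed. The converse is immediate.
\end{proof}

If $K=J*K'$ and $\iota$ takes values in $K'$, then $\underline K\simeq SJ\wedge\underline K'$, naturally in $K'$. Here $SJ$ is the unreduced suspension. For $J=S(W)$ it is the representation sphere $S^W$.

In the rest of this section $\Gamma=\OO(2)$, with rotation subgroup $T$ and a reflection subgroup $C_2$. Let $\sigma$ be the sign representation. Let $U$ and $U'$ be copies of $\mathbb C$ on which $T$ acts with weights 1 and 2 and $C_2$ acts by conjugation. The equivariant map $U\to U'$ given by $z\mapsto z^2/|z|$ is called \emph{squaring}. For a $\Gamma$-space $X$, let $X^s$ be the set of points with nontrivial isotropy.

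\begin{lemma}\label{initial}
\begin{enumerate}
\item The restriction maps between the groups $H^*(S(mU)/\Gamma,S(mU)^s/\Gamma;\F_2)$ for varying $m$ are surjective.
\item For $u\in\Z_{(2)}$ there is an invariant map $S(4U)\to B$ which pulls back the generator of $H^4(B)$ to $2u\,c_1^2\in H^4(\CP^3)$, where $\CP^3=S(4U)/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Borel construction of $S(mU)^s$ is $\RP^{m-1}\times\RP^\infty$. In Borel cohomology, restriction to it is the injection
$$\F_2[w_1,w_2]/(w_2^m)\to\F_2[a,b]/(a^m),\qquad w_1\mapsto a+b,\quad w_2\mapsto ab.$$
The group in (1) is its cokernel, shifted up by one degree. This proves (1).

For $m=4$, the cokernel in degree 3 is spanned by $a^3$ and $a^2b$, and $Sq^2$ annihilates both. Since $S(4U)^s/\Gamma=\RP^3$, it follows that $Sq^2$ vanishes on $H^4(S(4U)/\Gamma;\F_2)$. This orbit space has dimension 6, so every map from it to $K(\Z_{(2)},4)$ lifts to $B$. Apply this to the transfer of $u\,c_1^2$.
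\end{proof}

Put $S=S(4U)$. Let $X=S\times S(4U)$ and $X'=S\times S(4U')$ be the bundles over $S$ whose base sections are the identity and coordinatewise squaring. Squaring gives a fiberwise map $\lambda\colon X\to X'$ of degree 16 between $S^7$-bundles.

The orbit spaces below have dimension at most 13, and $\pi_i(S^7)$ is stable for $i\le13$, so the homotopy classes in question can be computed stably. We need one fact about the Adams $E_2$-term in filtrations $s\ge3$ and stems $\le6$. For the sphere it consists of the tower $h_0^s$ and one class in stem 3. Hence for the mod 2 Moore spectrum it consists of one class, which lies in stem 4 and filtration 3.

\begin{lemma}\label{circle}
There is a $T$-equivariant fiberwise map $g\colon X\to X'$ of degree 2, and $\lambda\simeq8g$ as $T$-equivariant maps.
\end{lemma}

\begin{proof}
The $T$-equivariant classes are the maps to $S^0$ from the Thom spectrum of $4U-4U'$ over $\CP^3$. The Stiefel--Whitney classes of this bundle vanish. So the 4-cell is attached to $S^0\vee S^2$ by $(2m\nu,\eta)$ for some $m$. The map $(2,m\eta^2)$ extends over this cell, and it extends over the 6-cell because the 5-stem is zero. This gives $g$.

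Both $\lambda$ and $8g$ have degree 16 and Adams filtration $\ge4$. In these filtrations the $E_2$-term in stem 0 consists only of the tower that detects the degree.
\end{proof}

The vector field $v\mapsto\sqrt{-1}\,v$ on $S$ splits off a smash factor $S^\sigma$ from $X$. The pinch map of $S^\sigma$ gives an equivariant map $X\to(\Gamma/T)_+\wedge X$ which is trivial on $X^s$. Composing with it turns a $T$-equivariant map $\theta$ defined on $X$ into a $\Gamma$-equivariant map $\tr(\theta)$.

Filter $S$ by the spheres $S(mU)$. The successive quotients are $\Gamma_+\wedge_{C_2}S^{m+m\sigma}$ for $0\le m\le3$. Over each of these cells, $X$ and $X'$ are trivial with fiber $S^{3+4\sigma}$.

\begin{lemma}\label{orthogonal}
Up to $\Gamma$-equivariant fiberwise homotopy, $\lambda$ is obtained from $\tr(4g)$ by altering it over the top cell by four times a $C_2$-map $S^{6+7\sigma}\to S^{3+4\sigma}$.
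\end{lemma}

\begin{proof}
Equivariant fiberwise maps $X\to X'$ that are trivial on $X^s$ are sections of an $S^7$-bundle over the pair $(X/\Gamma,(X^s\cup S)/\Gamma)$. Let $Y$ be the spectrum of stable sections. The filtration of $S$ gives a filtration of $Y$. Its $m$-th layer is the spectrum of $C_2$-maps from
$$S^{m+3+(m+4)\sigma}/S^{m+3}\cong\Sigma^{m+4}S((m+4)\sigma)_+$$
to $S^{3+4\sigma}$. By Atiyah duality this layer is $\Sigma^{-m}\RP^3_{-m}$. The Thom space of $X$ over $S(mU)$ suspends to $S((m+4)U)/S(4U)$. So by Lemma \ref{initial}(1) the filtration of $Y$ gives short exact sequences in mod 2 homology, and hence long exact sequences of Adams $E_2$-terms.

Factor $\lambda$ by squaring one coordinate at a time. Every point of $X^s$ is in the orbit of a pair of real vectors. The first squaring sends real vectors into a hemisphere, where they can be moved linearly and equivariantly to the base section. So the first factor can be made trivial on $X^s$. The other three factors have degree 2, so they induce zero on the mod 2 homology of the section spectra. Thus $\lambda$ defines an element of $\pi_0(Y)$ of Adams filtration $\ge3$. The element $\tr(4g)$ also has filtration $\ge3$ and degree 16. Put $d=\lambda-\tr(4g)$.

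Consider the $E_2$-terms of the layers in stem 0 and filtrations $s\ge3$, and decompose each layer into Moore spectra $\RP_{2i-1}^{2i}$ and spheres. For $m=0$ there is only the tower that detects the degree. For $m=1,2$ there is nothing. For $m=3$ there is at most the tower on the top cell of $\RP^3_{-3}$, together with one class from $\RP^0_{-1}$ which lies in the $E_2$-term of $\RP^2_{-3}$.

We claim that these last classes are represented by elements of $4\pi_3(\RP^3_{-3})$. For the tower, use the multiples of the attaching map of the 4-cell, which has degree 2 on the 3-cell. For the other class, consider the cofibration
$$\RP^2_{-1}\to\RP^2_0=S^0\vee\RP^2\xrightarrow{(2,\bar\eta)}S^0.$$
It identifies $\pi_3(\RP^2_{-1})$ with the kernel of $(2,\pm2)\colon\Z/8\oplus\Z/4\to\Z/8$, which is cyclic of order 8. A generator lifts to some $\beta\in\pi_3(\RP^2_{-3})$, because the 5-stem of the Moore spectrum is zero. Then $4\beta$ is nonzero and has filtration $\ge3$, so it represents the class in question.

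Since $d$ has degree 0, its leading term comes from the layer $m=3$. We can therefore raise its filtration indefinitely by subtracting elements of the image of $4\pi_3(\RP^3_{-3})$. Submodules of $\pi_0(Y)$ are 2-adically closed, so $d$ lies in this image.
\end{proof}

\begin{proposition}\label{doubleO}
Let $W$ be a representation of $\OO(2)$ with $W=0$ or $\dim W\ge8$, and let $f\colon S(W\oplus4U')\to B$ be invariant. Then the pullback of $f$ to $S(W\oplus4U)$ by squaring extends to an invariant map on $S(W\oplus8U)$.
\end{proposition}

\begin{proof}
By Lemma \ref{extension}, we must show that $\underline f\circ(1\wedge\lambda)\colon S^W\wedge X\to\underline B$ is trivial. Put $y=\underline f\circ(1\wedge g)$, which is a fiberwise map over $\CP^3$. By Lemma \ref{orthogonal}, our map is obtained from $\tr(4y)$ by altering it by four times an element of
$$[(S^{6+7\sigma}\wedge S^W)/C_2,B]\cong[(S^{7\sigma}\wedge S^W)/C_2,\Omega^5S^3].$$
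By Theorem \ref{exponent}, 4 annihilates this group. So it suffices to show that $4y=0$.

If $\dim W\ge8$, the source of $y$ is a sixfold fiberwise suspension. Moreover, the base section $\CP^3\to B$ compresses into $\HP^1$. So Theorem \ref{exponent} gives $4y=0$.

Suppose that $W=0$. Over $\CP^1$ both $X$ and $\underline B$ are trivial, so the fiberwise maps there form the group $\pi_7(B)\oplus\pi_9(B)\cong\Z/4\oplus\Z/2$. The first component of $y$ is even because $g$ has degree 2. Thus $2y$ vanishes over $\CP^1$. It also vanishes over $\CP^2$, since $\pi_{11}(B)=0$. Hence $2y$ comes from $\pi_{13}(B)\cong(\Z/2)^2$, and $4y=0$.
\end{proof}

\section{Invariant maps: the cases of $\Pin(2)$ and $\SU(2)$}

Let $N=\Pin(2)=T\cup\mathbf jT$ be the normalizer of the maximal torus $T$ of $G$. For even $s$, let $U_s$ be $\mathbb C$ with $T$ acting by weight $s$ and $\mathbf j$ by conjugation. Then $U_s$ and $U_{2s}$ are the representations $U$ and $U'$ of $N/C_s\cong\OO(2)$.

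Let $W$ be a sum of copies of $\HH$ and the $U_s$ with $\dim W\ge6$. Then $H^4(S(W)/T;\mathbb Q)\cong H^4(BT;\mathbb Q)\cong H^4(B;\mathbb Q)$, so an $N$-invariant map $S(W)\to B$ has a \emph{degree}. The degree is preserved by pulling back along equivariant maps.

We first give two ways of passing from $N$ to $G$. The complex $A$ in the next proof is the one underlying the decomposition of $BS^3$ in \cite{DMW}.

\begin{lemma}\label{descent}
If an $N$-invariant map $f\colon S(b\HH)\to B$ extends invariantly over $S(U_4\oplus b\HH)$, then it is $N$-invariantly homotopic to a $G$-invariant map.
\end{lemma}

\begin{proof}
Put $S=S(b\HH)$. We have $S(U_4)=N/Q_8$, where $Q_8$ is the quaternion group, so $f$ extends over the mapping cone of $S/Q_8\to S/N$. Let $S^4$ be the unit sphere of traceless symmetric $3\times3$ matrices. As a $G$-space it is the double mapping cylinder of $G/N\leftarrow G/Q_8\to G/N'$, where $N'$ is a conjugate of $N$. Hence $f$ extends from $S/N$ to $(S\times S^4)/G$.

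The binary octahedral group $O$ acts on the circle $S^1\subset S^4$ of diagonal matrices through the symmetric group of order 6. Let $C$ be the mapping cylinder of $S^1\to S^1/C_3$, and let $A'$ be obtained by attaching $G\times_OC$ to $S^4$ along $G\times_OS^1$. The inclusion $S^4\to A'$ is a 2-local homology equivalence. So $f$ extends over $(S\times A')/G$.

The point $N/N\in S^1$ has stabilizer $Q_{16}$ in $O$, and its image in $S^1/C_3$ is fixed by $O$. The segment joining these two points gives a $G$-map to $A'$ from the double mapping cylinder $A$ of
$$G/N\leftarrow G/Q_{16}\to G/O.$$
The map $\widetilde H_*(G/Q_{16})\to\widetilde H_*(G/N)\oplus\widetilde H_*(G/O)$ is an isomorphism of $(\Z/2)^2$ in degree 1 and multiplication by 3 in degree 3, and the other groups vanish. So $A$ is 2-locally acyclic. Thus $(S\times A)/G\to S/G$ is a 2-local homology equivalence, and the extension of $f$ to $(S\times A)/G$ factors through it up to homotopy.
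\end{proof}

\begin{lemma}\label{transfer}
Let $b\ge8$. If a $G$-invariant map $f\colon S(b\HH)\to B$ has an $N$-invariant extension over $S((b+8)\HH)$, then it has a $G$-invariant one.
\end{lemma}

\begin{proof}
Apply Lemma \ref{extension} to an inclusion $S(8\HH)\to S(b\HH)$. The obstruction $\underline f$ is defined on an $S^{4b-1}$-bundle $X$ over $\HP^7$. Let $P=S(8\HH)/N$, which is an $\RP^2$-bundle over $\HP^7$. By assumption, the composite of $\underline f$ with the projection $X\wedge P_+\to X$ is trivial. The fiberwise Becker--Gottlieb transfer \cite{BG} desuspends to a map $X\to X\wedge P_+$, since $\dim\HP^7\le4b-3$. Its composite with the projection has degree $\chi(\RP^2)=1$, so it is a fiberwise equivalence. Hence $\underline f$ is trivial.
\end{proof}

Next we need an analogue of Proposition \ref{doubleO} in which $U_2$ is replaced by $\HH$. This requires two lemmas.

\begin{lemma}\label{HP3}
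If $f\colon\HP^3\to B$ has degree $k\equiv0\bmod8$, then the fourth power map of $\Omega^6f^*\ad$ is fiberwise null homotopic.
\end{lemma}

\begin{proof}
Let $\xi$ be the sum of two copies of the Hopf bundle over $B$, and let $a\colon S^0\to S^\xi$ be its zero section. The sphere bundle of $\xi$ is $\HP^1$. So by Theorem \ref{exponent}, the fourth power map of $\Omega^5\ad$ factors over $B$ as
$$\Omega^5\ad\xrightarrow{v}\map_*(S^\xi,\Omega^5\ad)\xrightarrow{a^*}\Omega^5\ad.$$
Pull this back to $\HP^3$. The 3-stem is $\Z/8$ and the 4-stem is zero. Therefore the fiberwise maps $S^1\to\Sigma S^{f^*\xi}$ form a subgroup of $H^8(\HP^3)\cong\Z_{(2)}$ which contains 8. The class of $\Sigma a$ is the Euler class $k^2$, so $\Sigma a=4a'$ for some $a'$.

It follows that $4\simeq4\circ\phi$ on $\Omega^6f^*\ad$, where $\phi=a'^*\circ\Omega v$. The map $\phi$ is trivial on the fiber, and $\HP^3$ is covered by four contractible open sets, so $\phi^4$ is trivial. Thus $4\simeq4\circ\phi^4$ is trivial.
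\end{proof}

The real representations of $N$ induced from the weights 1 and 2 of $T$ are $\HH$ and $2U_2$. So squaring induces an equivariant map $\HH\to2U_2$, which we again call squaring.

\begin{lemma}\label{norm}
As a stable fiberwise map over $S(4\HH)/N$, the squaring map $S^{4\HH}\to S^{8U_2}$ is divisible by 4.
\end{lemma}

\begin{proof}
Let $\Sph/m$ be the mod $m$ Moore spectrum. We first show that the unit extends to a $C_2$-map $\Sph/8\wedge\Sph/8\to\Sph/4$, where $C_2$ interchanges the factors of the source and acts trivially on the target. The source is
$$S^0\cup(C_{2+}\wedge e^1)\cup e^{1+\sigma}.$$
The unit of $\Sph/8$ extends over the middle cell. The remaining obstruction $c$ lies in $\pi_\sigma^{C_2}(\Sph/8)$. By the cofibration $C_{2+}\to S^0\to S^\sigma$, this group is the augmentation ideal of the Burnside ring modulo 8. It is cyclic of order 8, and its generator has degree 2 on geometric fixed points. On geometric fixed points the top cell is attached by degree 8, so $2c=0$. Hence $c$ vanishes modulo 4, and the extension exists.

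For a fiberwise spectrum over $BT$, define its norm over $BN$ by taking the smash product over the two points in each fiber of $BT\to BN$. Our map is the norm of the $T$-equivariant squaring map $S^{4U}\to S^{4U'}$. By Lemma \ref{circle}, the composite $S^{4U}\to S^{4U'}\wedge\Sph/8$ is trivial over $S(4U)/T$. So over $BT$ it factors through the zero section $S^{4U}\to S^{4U}\wedge S^{4U}$. Taking norms and applying the first paragraph, we find that $S^{4\HH}\to S^{8U_2}\wedge\Sph/4$ factors through the zero section $S^{4\HH}\to S^{4\HH}\wedge S^{4\HH}$. This zero section is trivial over $S(4\HH)/N$.
\end{proof}

\begin{proposition}\label{doubleN}
Let $J$ be a finite $N$-complex, possibly empty, and let $W$ be a representation of $N$ with $\dim W\ge6$. Let $f\colon J*S(W\oplus8U_2)\to B$ be invariant, and let $f'$ be its pullback to $J*S(W\oplus4\HH)$. Suppose that $f'|_{S(4\HH)}$ is invariantly homotopic to a $G$-invariant map of degree divisible by 8. Then $f'$ extends invariantly over $J*S(W\oplus8\HH)$.
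\end{proposition}

\begin{proof}
Apply Lemma \ref{extension} with $S=S(4\HH)$. The action of $N$ on $S$ is free, so we may work over the 14-dimensional complex $S/N$. The obstruction is $\underline f\circ(1_{SJ}\wedge\lambda)$, where $\lambda$ is the squaring map from the bundle with fiber $S(W\oplus4\HH)$ to the bundle with fiber $S(W\oplus8U_2)$.

These fibers have dimension at least 21. Hence the source of $\lambda$ is a sevenfold fiberwise suspension. Moreover, $\lambda$ lies in the stable range, so it is divisible by 4 by Lemma \ref{norm}. Thus the obstruction is four times a fiberwise map into $\Omega^7\underline B$, and it vanishes by Lemma \ref{HP3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The implication (1)$\Rightarrow$(2) is the K-theory calculation of \cite{FG}, localized at 2.

Assume (2). The case $m=2$ gives $k\equiv0$ or $1\bmod8$. Suppose that $v_2(k)\ge2j-1$ and $m=2^j\le n$. Then the product in \eqref{FG} has valuation
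$$v_2(k)+2v_2((m-1)!)=v_2(k)+2(m-1-j).$$
Since $v_2((2m)!)=2m-1$, we get $v_2(k)\ge2j+1$. So (3) follows by induction on $j$.

Assume (3). If $k\equiv1\bmod8$, then $k$ is the square of a 2-adic unit. So it is the degree of a self-map of the 2-completion of $\HP^\infty$ \cite{R}, and the arithmetic square gives a map $\HP^n\to B$ of degree $k$. It remains to realize $k=2^{2j+1}u$ on $\HP^{2^{j+1}-1}$, for $j\ge3$ and $u\in\Z_{(2)}$. Put $b=2^{j+1}-8$, which is a positive multiple of 8.

Lemma \ref{initial} gives an $N$-invariant map of degree $k$ on $S(4U_{2^j})$. Proposition \ref{doubleO} lets us replace summands $4U_{2s}$ by $8U_s$, one at a time. In this way we obtain maps of degree $k$ on the unit spheres of
$$8U_{2^{j-1}},\quad\dots,\quad2^jU_4,\quad4U_4\oplus bU_2.$$
Call the last map $f$. One more application gives a map on $S(8U_2\oplus bU_2)$. On $S(3U_2\oplus bU_2)$, this map agrees with the pullback of $f$ to $S(U_4\oplus3U_2\oplus bU_2)$. Together they define an invariant map on
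$$J*S(3U_2\oplus bU_2),\qquad J=S(U_4)\sqcup S(5U_2).$$

Now apply Proposition \ref{doubleN} $b/8$ times, keeping $3U_2$ inside $W$. Its hypothesis holds each time by Lemma \ref{descent}, because $J$ contains $S(U_4)$. We obtain an invariant map on $J*S(3U_2\oplus b\HH)$. Let $h$ be its restriction to $S(b\HH)$.

The map $h$ extends over $S(U_4\oplus b\HH)$, so by Lemma \ref{descent} we may assume that it is $G$-invariant. It also extends $N$-invariantly over $S(b\HH\oplus8U_2)$. Proposition \ref{doubleN} applies to this extension with $J=\emptyset$ and $W=b\HH$, because the inclusion of $S(4\HH)$ in $S(b\HH\oplus4\HH)$ deforms equivariantly into $S(b\HH)$. Hence $h$ has an $N$-invariant extension over $S((b+8)\HH)$. By Lemma \ref{transfer} it has a $G$-invariant one, which is a map $\HP^{2^{j+1}-1}\to B$ of degree $k$. Restricting it to $\HP^n$ and applying cellular approximation gives (1).
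\end{proof}

\end{document}
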